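\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbY}{\mathbb{Y}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mbA}{\mathbf{A}}
\newcommand{\mbF}{\mathbf{F}}
\newcommand{\mbH}{\mathbf{H}}
\newcommand{\mbV}{\mathbf{V}}
\newcommand{\mbf}{\mathbf{f}}
\newcommand{\mbu}{\mathbf{u}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcU}{\mathcal{U}}
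\newcommand{\mcV}{\mathcal{V}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\GK}{GKdim}

\title{Primitive ideals of the Yangian of a simple Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Duflo's theorem for the Yangian $Y(\mfg)$ of an arbitrary complex simple Lie algebra: every primitive ideal is the annihilator of a simple highest weight module. The main step concerns the generating matrix $T(u)$ of the $R$-matrix presentation attached to a suitable finite-dimensional module. We show that, modulo any nonzero primitive ideal, this matrix is a rational function of $u$ with a scalar denominator. It follows that all proper primitive quotients of $Y(\mfg)$ are Noetherian, and that only finitely many simple highest weight modules share a given nonzero annihilator. We then prove that $Y(\mfg)$ is a Jacobson ring whose nonzero prime ideals satisfy the Dixmier--Moeglin equivalence.
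\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Yangian $Y(\mfg)$ of a complex simple Lie algebra $\mfg$ was introduced by Drinfeld \cite{Dr1} as a source of rational solutions of the quantum Yang--Baxter equation. Its finite-dimensional simple modules were classified in \cite{Dr2}. Its highest weight modules have since been tied to finite $W$-algebras \cite{BK}, to slices in the affine Grassmannian \cite{KWWY}, and to categorification \cite{KTWWY,KLLPW}. Much less is known about general simple modules. For enveloping algebras, the accepted substitute for a list of all simple modules is a description of their annihilators, the primitive ideals, and it rests on two theorems. Duflo \cite{Du} proved that each primitive ideal of $U(\mfg)$ is the annihilator of a simple highest weight module. Dixmier and Moeglin \cite{Di,Mo} proved that a prime ideal is primitive if and only if it is rational, and if and only if it is locally closed in the prime spectrum.

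To our knowledge, neither theorem has been established for $Y(\mfg)$, even when $\mfg=\mathfrak{sl}_2$. The study of a primitive ideal of $U(\mfg)$ begins with its central character, which replaces $U(\mfg)$ by an algebra with finitely many prime ideals. The Yangian has trivial center and infinite Gelfand--Kirillov dimension, so this first step is missing. It does have a natural family of proper quotients, the truncated Yangians of \cite{KWWY}, and Hernandez and Zhang \cite{HZ} proved that every simple highest weight module with rational highest weight factors through one of them. Their theorem does not say whether other simple modules produce other ideals. In the classical limit, Biswal and Sierra \cite{BS} showed that proper quotients of the enveloping algebras of current and loop algebras have polynomial growth. Petukhov and Sierra \cite{PS} recently constructed a chain of ideals in $U(\mfg[z^{\pm1}])$ which eventually lies inside any given nonzero ideal, and a paper on primitive ideals for loop algebras is listed in the bibliography of \cite{Pe}.

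Our approach comes from Wendlandt's work \cite{We} on the $R$-matrix presentation, from which we take two ideas. The first is that the matrix $T_V(u)$ obtained by evaluating one leg of the universal $R$-matrix on \emph{any} non-trivial finite-dimensional simple module $V$ generates $Y(\mfg)$, with leading terms given by the classical $r$-matrix. We may therefore choose $V$ to suit the problem. The second is that the ambiguity of a scalar factor in $T_V(u)$ can be removed because the square of the antipode is a non-trivial shift. Here this fact produces a non-split extension $0\to W\to E\to\C\to0$ with $W$ simple, and we work with $T(u)=T_W(u)$.

The first main goal of this paper is to find a replacement for the central character. We prove that for every nonzero primitive ideal $P$ there is a monic polynomial $q(u)\in\C[u]$ such that
\begin{equation*}
q(u)T(u)\ \text{ is a polynomial in $u$ modulo } P:
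\end{equation*}
see Theorem \ref{T:rat}. After recalling the necessary background in Sections \ref{Sec:Pre} and \ref{Sec:Y}, we study in Section \ref{Sec:large} how a nonzero ideal acts on a long tensor product whose spectral parameters tend to infinity. In Section \ref{Sec:rat} this yields a relation between products of many copies of $T_E(u)$, which a theorem of Martindale converts into a statement about a single copy.

The second goal is to deduce the two classical theorems. Section \ref{Sec:trunc} treats the quotient of $Y(\mfg)$ in which $q(u)T(u)$ is polynomial. It is Noetherian and has finitely many prime ideals, each of which is the annihilator of a simple highest weight module: see Theorem \ref{T:trunc}. In Section \ref{Sec:Duflo} we conclude that $\mbf\mapsto\Ann L(\mbf)$ maps the set of rational highest weights onto the set of nonzero primitive ideals, with finite fibers, while all other simple highest weight modules are faithful: see Theorem \ref{T:Duflo} and Corollary \ref{C:fibers}. Theorem \ref{T:DM} shows that every prime ideal is an intersection of primitive ideals, and gives the Dixmier--Moeglin equivalence for all nonzero primes.

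We end with two remarks. First, Ginzburg \cite{Gi} extended Duflo's theorem to algebras with a triangular structure, using a Jacquet functor and Gabber's separation theorem. His hypotheses require the algebra to be a finitely generated bimodule over two subalgebras which are either commutative or generated by finite-dimensional nilpotent Lie algebras, and we do not know of such subalgebras in our setting. We keep the idea of the Jacquet functor, but replace the separation theorem by a dimension count in the affine Grassmannian. Second, like Duflo's original theorem, ours does not determine which highest weights have the same annihilator. That question is not addressed here.

\section{Preliminaries}\label{Sec:Pre}

\subsection{Lie algebras and principal parts}

Algebras are unital and, unless another field is named, defined over $\C$. Ideals are two-sided. We equip $\mfg$ with its Killing form, fix an orthonormal basis $\{X_\lambda\}_{\lambda\in\Lambda}$, and set $\Omega=\sum_\lambda X_\lambda\ot X_\lambda$. The eigenvalue of $\sum_\lambda X_\lambda^2$ in the adjoint representation is denoted $c_\mfg$; it is nonzero. We also fix a Cartan subalgebra and simple roots $\{\alpha_i\}_{i\in\mathbf I}$. The height $\hgt\mu$ of an element of the coroot lattice is the sum of its coefficients in the basis of simple coroots.

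Let $A$ be an algebra and write $\C[\mbu]=\C[u_1,\ldots,u_m]$. We set
\[
\mcP_m(A)=\Hom_\C(\C[\mbu],A),
\]
and denote the value of $\alpha\in\mcP_m(A)$ on $g$ by $\langle\alpha,g\rangle$. This space is an $A[\mbu]$-bimodule: $A$ acts on values, and $\langle f\alpha,g\rangle=\langle\alpha f,g\rangle=\langle\alpha,fg\rangle$ for $f\in\C[\mbu]$. The residue pairing identifies $\mcP_1(A)$ with $A(\!(u^{-1})\!)/A[u]$. Given $\alpha_1,\ldots,\alpha_m\in\mcP_1(A)$, we write $\alpha_m(u_m)\cdots\alpha_1(u_1)$ for the element of $\mcP_m(A)$ which sends $\prod_jg_j(u_j)$ to $\langle\alpha_m,g_m\rangle\cdots\langle\alpha_1,g_1\rangle$.

\subsection{Rational ideals}

The extended centroid $C$ of a prime algebra $A$ is the center of its Martindale ring of quotients. It is a field, and for each $c\in C$ there is a nonzero $a\in A$ with $ca\in A$. The subring $AC$ is called the central closure of $A$. A prime ideal is \emph{rational} if the extended centroid of the corresponding quotient is $\C$. It is \emph{locally closed} if it differs from the intersection of all prime ideals strictly containing it.

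We call a nonzero algebra $A$ over a field $\Bbbk$ \emph{closed} if the map $A\ot_\Bbbk A\to\End_\Bbbk A$ sending $a\ot b$ to $y\mapsto ayb$ is injective.

\begin{lemma}\label{L:closed}
The following statements hold.
\begin{enumerate}
\item The central closure of a prime algebra is closed over the extended centroid.
\item Primitive ideals of a $\C$-algebra of countable dimension are rational.
\item A closed algebra is prime, and it remains closed after an extension of scalars.
\item If $A$ is closed and $\sum_ia_0^iy_1a_1^i\cdots y_ma_m^i=0$ for all $y_1,\ldots,y_m\in A$, then $\sum_ia_0^i\ot\cdots\ot a_m^i=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is due to Martindale \cite{Ma}; see also \cite[Chapter 7]{Br}. The extended centroid of a primitive algebra embeds in the endomorphism ring of a faithful simple module \cite{Ma}. In the setting of (2) this ring is a division algebra of countable dimension over $\C$, so it equals $\C$. Part (3) is immediate from the definition. For (4), write the tensor as $\sum_kw_k\ot b_k$ with the $b_k\in A$ linearly independent. Letting only $y_m$ vary, we see that each $w_k$ satisfies the hypothesis with $m-1$ in place of $m$. Thus $w_k=0$ by induction.
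\end{proof}

\subsection{Growth}

A filtered algebra $B=\bigcup_{n\geq0}B_n$ has subexponential growth if each $B_n$ is finite-dimensional and $\limsup_n(\dim B_n)^{1/n}\leq1$. The next lemma is well known.

\begin{lemma}\label{L:growth}
If $B\neq0$ has subexponential growth, then a finitely generated right $B$-module has no free submodule of infinite rank.
\end{lemma}

\begin{proof}
Suppose that $e_1,\ldots,e_k$ generate the module and that it contains $2k$ elements which are independent over $B$. These lie in $\sum_ie_iB_s$ for some $s\geq1$. Then $2k\dim B_n\leq k\dim B_{n+s}$ for all $n$, which forces exponential growth.
\end{proof}

Suppose next that $A$ is filtered by finite-dimensional subspaces and that $\gr A$ is commutative and finitely generated. We will use the following standard facts \cite{KL}. The algebra $A$ is Noetherian. The Gelfand--Kirillov dimension $\GK M$ of a cyclic module is the Krull dimension of $\gr M$. In a short exact sequence of finitely generated modules, the dimension of the middle term is the maximum of the other two. Finally, if $A$ is prime, then $\GK A/I<\GK A$ for each nonzero proper ideal $I$.

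\section{The Yangian and its generating matrices}\label{Sec:Y}

In this section we collect the properties of $Y=Y(\mfg)$ that will be needed, using the conventions of \cite{We}.

\subsection{The Hopf algebra structure}

The algebra $Y$ is generated by $\mfg$ and by elements $J(x)$, depending linearly on $x\in\mfg$, which satisfy $[x,J(x')]=J([x,x'])$. The remaining relations \cite{Dr1} will not be needed. Note that if $\mfg$ acts by zero on a module, then so does $J(\mfg)$. The elements of $\mfg$ are primitive, the counit $\epsilon$ vanishes on $J(\mfg)$, and
\begin{equation}\label{Hopf}
\Delta(J(x))=J(x)\ot1+1\ot J(x)+\tfrac12[x\ot1,\Omega],\qquad S(J(x))=-J(x)+\tfrac14c_\mfg x.
\end{equation}
We write $\Delta(y)=\sum y_{(1)}\ot y_{(2)}$, and $\Delta^{(n)}:Y\to Y^{\ot n}$ for the iterated coproduct. The assignment $\deg x=0$, $\deg J(x)=1$ defines a filtration $\mbF$. One has $\gr_\mbF Y\cong U(\mfg[z])$, the symbol of $J(x)$ being $xz$ \cite[Proposition 2.2]{GRW}.

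The formulas $\tau_u(x)=x$ and $\tau_u(J(x))=J(x)+ux$ define a Hopf algebra automorphism of $Y[u]$ over $\C[u]$, and $S^2=\tau_{-c_\mfg/2}$. For a representation $\rho:Y\to\End V$ we put $\rho_u=\rho\circ\tau_u$, and we denote by $V(u)$ the resulting module structure on $V[u]$. The dual module $V^*$ is defined by $y\xi=\xi\circ\rho(S(y))$.

\begin{theorem}[{\cite[Theorem 3]{Dr1}}; see also \cite{GTW}]\label{T:R}
There is a series $\mcR(u)=1+\Omega u^{-1}+\cdots\in(Y\ot Y)[\![u^{-1}]\!]$ which solves the quantum Yang--Baxter equation and satisfies
\begin{gather*}
(\id\ot\Delta)\mcR(u)=\mcR_{12}(u)\mcR_{13}(u),\qquad(\epsilon\ot\id)\mcR(u)=1=(\id\ot\epsilon)\mcR(u),\\
(\id\ot\tau_u)\Delta(y)\cdot\mcR(u)=\mcR(u)\cdot(\id\ot\tau_u)\Delta^{\mathrm{op}}(y)\quad\text{for all }y\in Y.
\end{gather*}
\end{theorem}

Replacing $y$ by $\tau_a(y)$ and $u$ by $b-a$, we may write the last identity as
\begin{equation}\label{swap}
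(\tau_a\ot\tau_b)\Delta(y)\cdot\mcR(b-a)=\mcR(b-a)\cdot(\tau_a\ot\tau_b)\Delta^{\mathrm{op}}(y).
\end{equation}

\subsection{Highest weight modules}\label{ssec:hw}

In the current presentation \cite{Dr2,GRW}, $Y$ has generators $x_{i,r}^\pm$ of weight $\pm\alpha_i$ and $h_{i,r}$ of weight zero, where $i\in\mathbf I$ and $r\geq0$. The defining relations have rational coefficients and include $[x^+_{i,r},x^-_{j,s}]=\delta_{ij}h_{i,r+s}$. The $h_{i,r}$ freely generate a commutative subalgebra $Y^0$. If $Y^\pm$ is the subalgebra generated by the $x^\pm_{i,r}$, then $Y\cong Y^-\ot Y^0\ot Y^+$ as a vector space \cite{Le}. Let $\eta=\epsilon\ot\id\ot\epsilon:Y\to Y^0$.

A \emph{highest weight} is a character $\mbf:Y^0\to\C$. It is \emph{rational} if each series $1+\sum_r\mbf(h_{i,r})u^{-r-1}$ is the expansion of a rational function. There is a unique simple module $L(\mbf)$ containing a nonzero vector which is killed by all $x^+_{i,r}$ and on which $Y^0$ acts through $\mbf$. The diagonal matrix coefficient of this vector is $\mbf\circ\eta$, so by simplicity
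\begin{equation}\label{Ann}
\Ann L(\mbf)=\{y\in Y:\mbf(\eta(YyY))=0\}.
\end{equation}

\begin{theorem}[\cite{HZ}]\label{T:HZ}
If $\mbf$ is rational, then $L(\mbf)$ factors through a truncated Yangian. In particular, $\Ann L(\mbf)\neq0$.
\end{theorem}

This theorem is used only in Corollary \ref{C:fibers} and Remark \ref{R:zero}.

\subsection{Generating matrices}

For a finite-dimensional representation $\rho:Y\to\End V$, set
\[
T_V(u)=(\rho\ot\id)\mcR(-u)=1+\sum_{r\geq1}T^{(r)}u^{-r}\in\End V\ot Y[\![u^{-1}]\!].
\]
By Theorem \ref{T:R}, its entries satisfy $\Delta(t_{ij}(u))=\sum_kt_{ik}(u)\ot t_{kj}(u)$, and
\begin{equation}\label{inter}
\sum\big(\rho_u(y_{(1)})\ot y_{(2)}\big)T_V(u)=T_V(u)\sum\rho_u(y_{(2)})\ot y_{(1)}.
\end{equation}
With $T=T_V$ and $R(u)=(\rho\ot\rho)\mcR(-u)$, we also have
\begin{equation}\label{RTT}
R(u-w)T_1(u)T_2(w)=T_2(w)T_1(u)R(u-w).
\end{equation}

\begin{theorem}[{\cite[Theorems 6.2 and 6.5]{We}}]\label{T:We}
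Let $V$ be simple and non-trivial. Then the entries of the matrices $T^{(r)}$ generate $Y$, with defining relations \eqref{RTT} and $S^2(T(u))=T(u+\frac12c_\mfg)$. Moreover, $T^{(r)}\in\End V\ot\mbF_{r-1}Y$, and its symbol is $-\sum_\lambda\rho(X_\lambda)\ot X_\lambda z^{r-1}$.
\end{theorem}

Keep $V$ simple and non-trivial. Let $G\subset SL(V)$ be the connected group with Lie algebra $\mfg$, and let $\mcG$ be the kernel of $G(\C[\![u^{-1}]\!])\to G$. Its coordinate ring $\mcO(\mcG)$ is generated by the entries of the coefficients of the tautological matrix $g(u)=1+\sum_rg^{(r)}u^{-r}$, and is graded by $\deg g^{(r)}=r$. That $Y$ quantizes $\mcG$ is known \cite{KWWY,IR}. We include a proof because we need the symbol of $T_V(u)$ for arbitrary $V$.

\begin{proposition}\label{P:gr}
There is a filtration $\mbH$ of $Y$ such that $T^{(r)}\in\End V\ot\mbH_rY$ and $\gr_\mbH Y\cong\mcO(\mcG)$, the symbol of $T^{(r)}$ being $g^{(r)}$. The induced Poisson bracket is
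\begin{equation}\label{Poisson}
\{g_1(u),g_2(w)\}=\frac{1}{u-w}\big[(\rho\ot\rho)\Omega,\,g_1(u)g_2(w)\big].
\end{equation}
With respect to $\mbH$, the algebra $Y$ has subexponential growth.
\end{proposition}

\begin{proof}
In any bialgebra, put $\delta_n=(\id-\epsilon)^{\ot n}\Delta^{(n)}$. For $Z\subset\{1,\ldots,n\}$, let $\delta_Z(y)$ be $\delta_{|Z|}(y)$ placed in the tensor factors indexed by $Z$. Then $\Delta^{(n)}=\sum_Z\delta_Z$, and hence
\[
\delta_n(yy')=\sum_{Z\cup Z'=\{1,\ldots,n\}}\delta_Z(y)\delta_{Z'}(y').
\]
It follows that the spaces $\mbH_nY=\Ker\delta_{n+1}$ form a multiplicative filtration, and that the maps $\delta_n$ embed $\gr_\mbH Y$ in $\bigoplus_nY^{\ot n}$ with its shuffle product. The coproduct formula for $T(u)$ shows that $\delta_{r+1}$ kills the entries of $T^{(r)}$ and that
\[
\delta_r(t_{ij}^{(r)})=\sum_{k_1,\ldots,k_{r-1}}t^{(1)}_{ik_1}\ot t^{(1)}_{k_1k_2}\ot\cdots\ot t^{(1)}_{k_{r-1}j}\in\mfg^{\ot r}.
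\]
In particular, $\mbH$ is exhaustive.

The same formula holds for $g^{(r)}$ in the Hopf algebra $\mcO(\mcG)$, whose degree one component we identify with $\mfg$ so that $g^{(1)}=T^{(1)}$. This Hopf algebra is the graded dual of $U(u^{-1}\mfg[u^{-1}])$, which is generated in degree one, so $\delta_n$ is injective on its degree $n$ component. We thus obtain an injective homomorphism $\mcO(\mcG)\to\gr_\mbH Y$ sending $g^{(r)}$ to the symbol of $T^{(r)}$.

By Theorem \ref{T:We}, ordered monomials in the elements $\tr_V(\rho(X_\lambda)T^{(r)})$ form a basis of $Y$. Writing $g(u)$ as an exponential, we see that the functions $\tr_V(\rho(X_\lambda)g^{(r)})$ freely generate $\mcO(\mcG)$. The $\mbH$-symbols of the basis monomials are therefore linearly independent, so they span $\gr_\mbH Y$. This proves surjectivity.

The top degree part of \eqref{RTT} is \eqref{Poisson}. The last assertion holds because the Hilbert series $\prod_{r\geq1}(1-s^r)^{-\dim\mfg}$ converges for $|s|<1$.
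\end{proof}

\section{Ideals at large values of the spectral parameters}\label{Sec:large}

In this section $I$ is an arbitrary nonzero proper ideal of $Y$. Our aim is Proposition \ref{P:monic}, which says that $I$ acts almost surjectively on certain long tensor products.

\subsection{Leading coefficients}

Fix $m\geq1$. Put $v=u_1$ and $c_j=u_j/u_1$ for $1\leq j\leq m$, and set $c_{m+1}=0$. These are $m+1$ distinct elements of the field $K=\C(c_2,\ldots,c_m)$. The ring $\mcL=K[v^{\pm1}]$ is the localization of $\C[\mbu]$ at all nonzero homogeneous polynomials. Subscripts $K$ and $\mcL$ will denote extension of scalars. Let $\bbY=Y^{\ot(m+1)}$, write $y^{(j)}$ for $y$ placed in its $j$-th factor, and consider the $\mcL$-algebra homomorphism
\[
\Phi=(\tau_{u_1}\ot\cdots\ot\tau_{u_m}\ot\id)\circ\Delta^{(m+1)}:Y_\mcL\to\bbY_\mcL.
\]
Define
\[
I_\infty=\{a\in\bbY_K:\Phi(y)=a+O(v^{-1})\text{ for some }y\in I_\mcL\},
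\]
and define $Y_\infty$ in the same way with $Y$ in place of $I$. Then $Y_\infty$ is a $K$-subalgebra of $\bbY_K$ and $I_\infty$ is an ideal of $Y_\infty$.

By \eqref{Hopf}, we have $\Phi(x)=\sum_jx^{(j)}$ and
\[
v^{-1}\Phi(J(x))\in\sum_jc_jx^{(j)}+v^{-1}\Big(\sum_jJ(x)^{(j)}+\mbF_0\bbY\Big),
\]
where $\mbF_0\bbY=U(\mfg)^{\ot(m+1)}$. Multiplying such expressions, we find that for $y\in\mbF_kY$, with image $\bar y$ in $\mbF_kY/\mbF_{k-1}Y$,
\begin{equation}\label{expand}
v^{-k}\Phi(y)=\sum_{i=0}^kv^{-i}\Phi_i(y),\qquad\Phi_i(y)\in\mbF_i\bbY_K.
\end{equation}
Moreover, the class of $\Phi_i(y)$ modulo $\mbF_{i-1}\bbY_K$ is the degree $i$ component of the image of $\bar y$ under the homomorphism
\begin{equation}\label{classical}
U(\mfg[z])\to U(\mfg[z])_K^{\ot(m+1)},\qquad xz^r\mapsto\sum_j\big(x(z+c_j)^r\big)^{(j)}.
\end{equation}

\begin{lemma}\label{L:dense}
We have $Y_\infty=\bbY_K$. Consequently, $I_\infty$ is an ideal of $\bbY_K$.
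\end{lemma}

\begin{proof}
Fix $x\in\mfg$ and choose lifts $x_k\in\mbF_kY$ of the elements $xz^k$. Given $\phi=\sum_k\phi_kz^k\in K[z]$, put $y_\phi=\sum_k\phi_kv^{-k}x_k$. By \eqref{expand} and \eqref{classical},
\[
\Phi(y_\phi)=\sum_j\phi(c_j)x^{(j)}+v^{-1}\Big(\sum_j\phi'(c_j)J(x)^{(j)}+a_\phi\Big)+O(v^{-2})
\]
with $a_\phi\in\mbF_0\bbY_K$. As the $c_j$ are distinct, the values $\phi(c_j)$ and $\phi'(c_j)$ can be prescribed freely. Taking $\phi(c_j)=\delta_{ij}$ gives $x^{(i)}\in Y_\infty$, so $\mbF_0\bbY_K\subset Y_\infty$. Taking $\phi(c_j)=0$ and $\phi'(c_j)=\delta_{ij}$, and using $vy_\phi$, we then get $J(x)^{(i)}\in Y_\infty$.
\end{proof}

\begin{lemma}\label{L:polar}
There is $m\geq1$, depending only on $I$, with the following property. For all non-trivial finite-dimensional simple $\mfg$-modules $D_1,\ldots,D_m$, the natural map
\[
I_\infty\cap\mbF_0\bbY_K\to\End D_1\ot\cdots\ot\End D_m\ot U(\mfg)_K
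\]
is surjective.
\end{lemma}

\begin{proof}
Choose a nonzero $p\in I$, say $p\in\mbF_kY\setminus\mbF_{k-1}Y$. Let $m$ be the degree of $\bar p\in U(\mfg[z])$ in the Poincar\'e--Birkhoff--Witt filtration. Since $I$ is proper, $m\geq1$. The symbol of $\bar p$ in $S^m(\mfg[z])$, summed over all orderings of its factors, gives a nonzero element
\[
\sigma(z_1,\ldots,z_m)\in\mfg[z]^{\ot m}=\mfg^{\ot m}[z_1,\ldots,z_m],
\]
which is homogeneous of degree $k$. In particular, $\sigma(c_1,\ldots,c_m)=v^{-k}\sigma(\mbu)\neq0$.

The image of the map in the lemma is an ideal, by Lemma \ref{L:dense}. It thus has the form $\bigotimes_j\End D_j\ot\mathfrak j$ for an ideal $\mathfrak j$ of $U(\mfg)_K$, and it contains the image of $\Phi_0(p)$. Hence, for any linear forms $\psi_j$ on $\End D_j$, which we also view as forms on $U(\mfg)$,
\begin{equation}\label{contract}
(\psi_1\ot\cdots\ot\psi_m\ot\id)\Phi_0(p)\in\mathfrak j.
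\end{equation}
Since $\C\oplus\mfg$ embeds in $\End D_j$, we can take $\psi_j(1)=0$ and prescribe $\psi_j|_\mfg$ arbitrarily.

Now $\Phi_0(p)$ is the image of $\bar p$ under $xz^r\mapsto\sum_jc_j^rx^{(j)}$. Expand a monomial of $\bar p$ by distributing its at most $m$ letters among the tensor factors. A term contributes to \eqref{contract} only if each of the first $m$ factors receives a letter. Each of them then receives exactly one, and the last factor receives none. Therefore \eqref{contract} is the scalar $(\psi_1\ot\cdots\ot\psi_m)\sigma(c_1,\ldots,c_m)$. It is nonzero for suitable $\psi_j$, so $1\in\mathfrak j$.
\end{proof}

\subsection{The action of an ideal on a tensor product}

Let $m$ be as in Lemma \ref{L:polar}. Given finite-dimensional $Y$-modules $E$ and $W$, consider the $Y$-module
\begin{equation}\label{F}
\bbF=W^*(u_m)\ot\cdots\ot W^*(u_1)\ot Y\ot E(u_1)\ot\cdots\ot E(u_m),
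\end{equation}
where the middle factor is the left regular module. As a vector space $\bbF=U[\mbu]$, with $U=(W^*)^{\ot m}\ot Y\ot E^{\ot m}$. Let $\bbF_{<\ell}$ be the subspace of elements of total degree less than $\ell$ in $\mbu$, and fix a basis $\mcB$ of $(W^*)^{\ot m}\ot1\ot E^{\ot m}$.

\begin{proposition}\label{P:monic}
Suppose that $\Hom_Y(E,W)=0$. Then there is a nonzero homogeneous polynomial $f\in\C[\mbu]$ such that
\[
fb\in I\bbF+\bbF_{<\deg f}\quad\text{for all }b\in\mcB.
\]
\end{proposition}

\begin{proof}
Put $D=W^*\ot E$. By permuting tensor factors we identify $U$ with $D^{\ot m}\ot Y$, the $j$-th copy of $D$ being formed by the two factors labeled $u_j$. This makes $U$ a $\bbY$-module, and we denote this action by $*$.

\noindent\textit{Step 1:} $I_\infty*U_K=U_K$.

We have $\Hom_Y(D,\C)\cong\Hom_Y(E,W)=0$, so $D$ has no nonzero quotient on which $\mfg$ acts by zero. Thus $D$ is generated over $Y$ by its non-trivial simple $\mfg$-submodules. For any choice $D_1,\ldots,D_m$ of these, $I_\infty*U_K$ contains $D_1\ot\cdots\ot D_m\ot1$ by Lemma \ref{L:polar}. It is a $\bbY_K$-submodule by Lemma \ref{L:dense}, so it equals $U_K$.

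\noindent\textit{Step 2:} If $y\in Y_\mcL$ satisfies $\Phi(y)=a+O(v^{-1})$ with $a\in\bbY_K$, and $w\in U_K$, then $yw=a*w+O(v^{-1})$ in $\bbF\ot_{\C[\mbu]}\mcL=U_\mcL$.

Extend the action \eqref{F} to $U_K(\!(v^{-1})\!)$, and regard its middle factor as having spectral parameter $c_{m+1}v=0$. If $i\neq j$, then $\mcR((c_i-c_j)v)$ is a well-defined series of the form $1+O(v^{-1})$. By \eqref{swap}, two adjacent factors with different spectral parameters can therefore be interchanged by a module isomorphism of the form $\text{flip}+O(v^{-1})$.

The factors of \eqref{F} can be brought into the order
\[
W^*(u_1)\ot E(u_1)\ot\cdots\ot W^*(u_m)\ot E(u_m)\ot Y
\]
without ever interchanging $W^*(u_j)$ and $E(u_j)$. On the reordered product, $y$ acts as $\Phi(y)*$. Hence $yw=\Psi^{-1}(\Phi(y)*\Psi w)$ for an operator $\Psi=1+O(v^{-1})$, which proves the claim.

By the two steps, for each $b\in\mcB$ the $\mcL$-span of $I\bbF$ contains an element $b+O(v^{-1})$. The degree in $v$ is the total degree in $\mbu$, so it remains to multiply these elements by a common homogeneous denominator $f$.
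\end{proof}

\section{Rationality of the generating matrix}\label{Sec:rat}

We now prove the first main result of the paper.

\subsection{The choice of a module}

On a finite-dimensional simple module, the matrix $T_V(u)$ of a simple module $V$ is in general rational only after multiplication by a scalar series. The next lemma provides a module for which no such factor will be needed.

\begin{lemma}\label{L:ext}
There is a non-split exact sequence of finite-dimensional $Y$-modules
\[
0\to W\to E\to\C\to0
\]
with $W$ simple and non-trivial. For any such sequence, $\Hom_Y(E,W)=0$.
\end{lemma}

\begin{proof}
Let $(\rho,V)$ be a non-trivial finite-dimensional simple module; these exist by \cite{Dr1}. Under $V^*\ot V\cong\End V$, an element $y$ acts by $\phi\mapsto\sum\rho(y_{(2)})\phi\rho(S(y_{(1)}))$. Suppose that $\phi\neq0$ is invariant. Then $\phi$ commutes with $\rho(\mfg)$. By \eqref{Hopf} and the identity $\sum_\lambda X_\lambda[x,X_\lambda]=-\frac12c_\mfg x$, it also satisfies
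\[
[\rho(J(x)),\phi]+\tfrac12c_\mfg\rho(x)\phi=0\quad\text{for all }x\in\mfg.
\]
Thus $\phi$ intertwines the simple representations $\rho\circ S^2$ and $\rho$, which are therefore isomorphic. Comparing the traces of $x'J(x)$ gives $\tr\rho(x'x)=0$ for all $x,x'\in\mfg$, which is false.

It follows that the evaluation map $V^*\ot V\to\C$ does not split. Hence $\Ext_Y^1(\C,W)\neq0$ for some composition factor $W$ of its kernel. This module is non-trivial, since $\mfg$, and thus $J(\mfg)$, acts by zero on any extension of $\C$ by $\C$.

A homomorphism $E\to W$ vanishes on $W$, as otherwise it would split the sequence. It then factors through $\C$, and so it is zero.
\end{proof}

For the rest of the paper we fix such a sequence and set $T(u)=T_W(u)$. The groups $G$ and $\mcG$ are those attached to $W$.

\begin{definition}\label{D:Iq}
For a monic polynomial $q\in\C[u]$, let $I_q$ be the ideal of $Y$ generated by the coefficients of the negative powers of $u$ in the entries of $q(u)T(u)$.
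\end{definition}

\subsection{The rationality theorem}

\begin{theorem}\label{T:rat}
Let $I$ be a nonzero ideal of $Y$ such that $A=Y/I$ is closed over $\C$. Then $I\supset I_q$ for some monic polynomial $q$. In particular, this holds for every nonzero ideal which is primitive or rational.
\end{theorem}

\begin{proof}
The second assertion follows from the first and Lemma \ref{L:closed}. Let $\rho$ denote the action of $Y$ on $E$. Since $E/W$ is trivial and $(\epsilon\ot\id)\mcR(u)=1$, the coefficients of $T_E(u)-1$ lie in $\Hom(E,W)\ot Y$. Let
\[
\theta\in\Hom(E,W)\ot\mcP_1(A)
\]
be the class of $T_E(u)-1$. For $\xi\in W^*$ and $e\in E$, let $\theta_{\xi,e}\in\mcP_1(A)$ be the corresponding matrix entry, and extend this notation $\C[u]$-bilinearly. As $T(u)$ is the restriction of $T_E(u)$ to $W$, it suffices to show that each $\theta_{\xi,e}$ is killed by a nonzero polynomial.

\noindent\textit{Step 1:} Construction of a bimodule $N$.

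By \eqref{inter} and the antipode axiom,
\begin{align*}
(1\ot y)T_E(u)&=\sum\big(\rho_u(S(y_{(1)}))\ot1\big)T_E(u)\big(\rho_u(y_{(3)})\ot y_{(2)}\big),\\
T_E(u)(1\ot y)&=\sum\big(\rho_u(y_{(1)})\ot y_{(2)}\big)T_E(u)\big(\rho_u(S(y_{(3)}))\ot1\big).
\end{align*}
Replacing $T_E(u)$ by $T_E(u)-1$ changes each side by a polynomial in $u$. Therefore
\begin{align}
y\,\theta_{\xi,e}&=\sum\theta_{\xi\circ\rho_u(S(y_{(1)})),\,\rho_u(y_{(3)})e}\;y_{(2)},\label{right}\\
\theta_{\xi,e}\,y&=\sum y_{(2)}\,\theta_{\xi\circ\rho_u(y_{(1)}),\,\rho_u(S(y_{(3)}))e}.\label{left}
\end{align}
Let $m$, $\bbF$, $\mcB$ and $f$ be as in Proposition \ref{P:monic}, which applies by Lemma \ref{L:ext}. Define a $\C[\mbu]$-linear map $\pi:\bbF\to\mcP_m(A)$ by
\[
\xi_m\ot\cdots\ot\xi_1\ot y\ot e_1\ot\cdots\ot e_m\mapsto\theta_{\xi_m,e_m}(u_m)\cdots\theta_{\xi_1,e_1}(u_1)\,y.
\]
Applying \eqref{right} $m$ times shows that $\pi$ is a homomorphism of left $Y$-modules. In particular, $\pi(I\bbF)=0$. The image $N$ of $\pi$ is an $A[\mbu]$-bimodule. The finite set $\pi(\mcB)$ generates $N$ as a right module and, by \eqref{left}, also as a left module.

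\noindent\textit{Step 2:} There is a nonzero $a\in A[\mbu]$ such that $Na=0$.

Let $\ell=\deg f$. After rescaling $f$, we can choose linear coordinates $w_1,\ldots,w_m$ in which $f$ is monic of degree $\ell$ in $w_1$. Put $B=A[w_2,\ldots,w_m]$. By Proposition \ref{P:monic}, $f\pi(b)\in\pi(\bbF_{<\ell})$ for all $b\in\mcB$. Division by $f$ and induction on the total degree then show that the elements $w_1^i\pi(b)$, with $0\leq i<\ell$ and $b\in\mcB$, generate $N$ as a right $B$-module.

The algebra $B$ has subexponential growth by Proposition \ref{P:gr}, and $A[\mbu]$ is a free right $B$-module of infinite rank. By Lemma \ref{L:growth}, the homomorphism
\[
A[\mbu]\to N^{\oplus\mcB},\qquad a\mapsto(\pi(b)a)_{b\in\mcB},
\]
has a nonzero element $a$ in its kernel. Since $\pi(\mcB)$ generates $N$ as a left module, $Na=0$.

\noindent\textit{Step 3:} Each $\alpha=\theta_{\xi,e}$ is killed by a nonzero polynomial.

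By \eqref{right}, the element $\alpha(u_m)y_m\cdots\alpha(u_1)y_1$ belongs to $N$ for all $y_1,\ldots,y_m\in A$. Hence
\begin{equation}\label{identity}
\alpha(u_m)y_m\cdots\alpha(u_1)y_1\,a=0.
\end{equation}
Write $a=\sum_kg_ka_k$, with the $a_k\in A$ linearly independent and the $g_k\in\C[\mbu]$ nonzero. Let $\beta\in\mcP_m(A^{\ot m})$ be the map sending $u_1^{r_1}\cdots u_m^{r_m}$ to $\langle\alpha,u^{r_m}\rangle\ot\cdots\ot\langle\alpha,u^{r_1}\rangle$. Evaluating \eqref{identity} on $g\in\C[\mbu]$ and applying Part (4) of Lemma \ref{L:closed}, we obtain
\[
\sum_k\langle\beta,g_kg\rangle\ot a_k=0.
\]
As $g$ is arbitrary, $g_1\beta=0$.

If the elements $u^r\alpha$, $r\geq0$, were linearly independent, then their $m$-fold tensor products would be linearly independent as well. These tensor products are the elements $u_1^{r_1}\cdots u_m^{r_m}\beta$, so this would contradict $g_1\beta=0$.
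\end{proof}

\section{Structure of the quotients by $I_q$}\label{Sec:trunc}

Throughout this section, $I$ is a proper ideal containing $I_q$ and $A=Y/I$. Associated graded objects are taken with respect to $\mbH$.

\subsection{Associated varieties}

Let $n_0=\deg q$. By Proposition \ref{P:gr}, the Poisson ideal $\gr I\subset\mcO(\mcG)$ contains the entries of $g^{(r)}$ for all $r>n_0$. Thus $\gr A$ is finitely generated and $A$ is Noetherian. Let $\mcV\subset\mcG$ be the zero set of $\gr I$, and put
\[
d=\dim\mcV=\GK A.
\]

Let $\mathsf h\in\mfg$ be the sum of the positive coroots, and let $A=\bigoplus_{k\in\Z}A_k$ be the decomposition into eigenspaces of $\ad\mathsf h$. We call $k$ the weight. By \eqref{inter} with $y=\mathsf h$, the induced grading of $\gr A$ corresponds to conjugation by the one-parameter subgroup $s^{\mathsf h}$ of $G$. Let $B^+$ (resp.\ $B^-$) be the quotient of $\gr A$ by the ideal generated by all elements of positive (resp.\ negative) weight, and let $\mcV^\pm\subset\mcV$ be the corresponding closed subsets.

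We recall some facts about the affine Grassmannian $\Gr=G(\!(w)\!)/G[\![w]\!]$. The kernel $\mcU$ of $G[w^{-1}]\to G$ is an open subset of the neutral component. The $G[\![w]\!]$-orbits $\Gr^\mu$ in this component are indexed by the dominant elements $\mu$ of the coroot lattice, and $\Gr^\mu$ is smooth and irreducible of dimension $2\hgt\mu$. By \cite[Theorem 3.2]{MV}, the points of $\Gr^\mu$ which tend to the base point under $s^{\mathsf h}$ as $s\to0$ form a subvariety of dimension $\hgt\mu$. The same is true for $s\to\infty$. We put $\mcU^\mu=\mcU\cap\Gr^\mu$, and regard $\mcU$ as a subset of $\mcG$.

\begin{lemma}\label{L:variety}
The variety $\mcV$ is a finite union of sets $\mcU^\mu$. Moreover, $\mcV^+\cap\mcV^-=\{1\}$ and $\dim\mcV^\pm\leq d/2$.
\end{lemma}

\begin{proof}
The points of $\mcV$ are polynomials in $w^{-1}$ of degree at most $n_0$, so $\mcV$ lies in finitely many of the sets $\mcU^\mu$. These sets are symplectic leaves \cite[\S2]{KWWY}, for the following reason. By \eqref{Poisson}, with $\rho\ot\rho$ omitted,
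\[
\{g_1(u),g_2(w)\}\,g_1(u)^{-1}=\frac{\Omega}{u-w}\,g_2(w)-g_2(w)\,\frac{g_1(u)\Omega g_1(u)^{-1}}{u-w}.
\]
Expand in $u^{-1}$ and take matrix entries in the first factor. We see that the Hamiltonian vectors at $g\in\mcU^\mu$ are the vectors $xg-gx'$, where $x$ runs over $\mfg[w]$ and $x'\in\mfg[w]$ depends on $x$ and $g$. In $\Gr$, this is the vector given by the action of $x$. The Hamiltonian vector fields are thus tangent to $\mcU^\mu$ and span its tangent spaces.

These vector fields preserve $\gr I$. If $\gr I$ vanishes at a point of $\mcU^\mu$, its restriction to $\mcU^\mu$ therefore vanishes there to infinite order. As $\mcU^\mu$ is smooth and irreducible, it is then contained in $\mcV$. This proves the first assertion.

The set $\mcV^+\cap\mcV^-$ consists of the points of $\mcV$ fixed by $s^{\mathsf h}$. Since $\mathsf h$ is regular, such a point is a polynomial map from the affine line to a maximal torus, so it is the constant map $1$. A point of $\mcV^\pm$ has a limit under $s^{\mathsf h}$, in a direction depending only on the sign. This limit is a fixed point, and thus equals $1$. Hence $\dim(\mcV^\pm\cap\mcU^\mu)\leq\hgt\mu\leq d/2$ for each $\mcU^\mu$ occurring in $\mcV$.
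\end{proof}

\subsection{The universal highest weight module}

Consider the left module $M^+=A/AA_{>0}$ and the right module $M^-=A/A_{<0}A$. Since $\gr M^\pm$ is a quotient of $B^\pm$, Lemma \ref{L:variety} gives
\begin{equation}\label{upper}
\dim\mbH_nM^\pm=O(n^{d/2}).
\end{equation}
Every module $L(\mbf)$ annihilated by $I$ is a quotient of $M^+$. The next lemma is proved by a standard argument; compare \cite[\S4]{Gi}.

\begin{lemma}\label{L:length}
The module $M^+$ has finite length, and its composition factors have the form $L(\mbf)$ with $\mbf$ rational.
\end{lemma}

\begin{proof}
The algebra $B^+$ is finitely generated and its weights are non-positive. Its weight zero part is finite-dimensional, because $\mcV^+\cap\mcV^-$ is a point. Hence each weight space of $B^+$ is finite-dimensional, and $M^+=\bigoplus_{k\leq0}M_k^+$ with each $M^+_k$ finite-dimensional.

In particular, there is a nonzero polynomial $\chi$ with $\chi(\mathsf h)\in AA_{>0}$. Let $\Sigma$ be its set of roots. Then $\chi(\mathsf h-k)$ annihilates $M_k^+$. It follows that the generalized eigenspaces of $\mathsf h$ in $M^+$ are finite-dimensional, with eigenvalues in $\Sigma-\Z_{\geq0}$.

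In a nonzero subquotient of $M^+$, choose an eigenvalue of maximal real part. Its generalized eigenspace is killed by $A_{>0}$, hence by $\chi(\mathsf h)$, so the eigenvalue lies in $\Sigma$. The length of $M^+$ is therefore at most the total dimension of the generalized eigenspaces indexed by $\Sigma$. The chosen eigenspace also contains an eigenvector for $Y^0$, so each simple subquotient has the form $L(\mbf)$.

If $e$ is a highest weight vector of this subquotient, then the vectors $x^-_{i,s}e$ span a finite-dimensional space. Applying $x^+_{i,r}$ to a non-trivial relation $\sum_sa_sx^-_{i,s}e=0$ gives $\sum_sa_s\mbf(h_{i,r+s})=0$ for all $r\geq0$. Thus $\mbf$ is rational.
\end{proof}

So far we do not know that $M^+$ is nonzero. We now show that it is as large as \eqref{upper} allows. The bimodule $Q$ in the proof is a graded version of the Jacquet module used in \cite{Gi}.

\begin{proposition}\label{P:half}
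The module $M^+$ is nonzero, and $\GK M^+=d/2$.
\end{proposition}

\begin{proof}
Let $\mbA=\bigoplus_n(\mbH_nA)\hbar^n$ be the Rees algebra and $\mbA_j$ its component of weight $j$. A superscript $(n)$ will denote the component of degree $n$ in $\hbar$.

\noindent\textit{Step 1:} Construction of a bimodule $Q$ with $\dim Q^{(n)}=\dim\mbH_nA$.

For $k\in\Z$, put
\[
\mbV^k=\sum_{l-j\geq k}\mbA_j\mbA_l,\qquad Q=\bigoplus_{k\in\Z}\mbV^k/\mbV^{k+1}.
\]
We have $\mbV^k=\mbA$ for $k\leq0$, since $a=1\cdot a=a\cdot1$. In a fixed degree $n$, the space $\mbV^k$ vanishes for large $k$, since only finitely many weights occur in $\mbH_nA$. This gives the stated dimension.

As $\mbA_j\mbV^k\mbA_l\subset\mbV^{k-j+l}$, the space $Q$ is an $\mbA$-bimodule, in which $\mbA_j$ shifts $k$ by $-j$ from the left and by $j$ from the right. It is generated by the class of $1$ in $\mbV^0/\mbV^1$. Since $Q$ has no components with $k<0$, this generator is killed by $\mbA_{>0}$ from the left and by $\mbA_{<0}$ from the right. Consequently, $Q/\hbar Q$ is a quotient of $B^+\ot B^-$, and $Q/(\hbar-1)Q$ is a quotient of $M^+\ot M^-$.

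\noindent\textit{Step 2:} The submodule $Q'$ of elements killed by a power of $\hbar$ satisfies $\dim Q'^{(n)}=O(n^{d-1})$.

By Lemma \ref{L:variety}, $B^+\ot B^-$ has Krull dimension at most $d$, so $\dim(Q/\hbar Q)^{(n)}=O(n^{d-1})$. The graded algebra $\mbA\ot_{\C[\hbar]}\mbA^{\mathrm{op}}$ is Noetherian, because its quotient by the central element $\hbar$ is. Hence $\hbar^sQ'=0$ for some $s$. Then $Q'\cap\hbar^sQ=0$, so $Q'$ embeds in $Q/\hbar^sQ$, and the estimate follows.

The kernel of $Q^{(n)}\to Q/(\hbar-1)Q$ is $Q'^{(n)}$, and its image lies in the image of $\mbH_nM^+\ot\mbH_nM^-$. By the two steps, there is $c>0$ such that
\[
\dim\mbH_nM^+\cdot\dim\mbH_nM^-\geq\dim\mbH_nA-\dim Q'^{(n)}\geq cn^d
\]
for all large $n$. Together with \eqref{upper}, this proves the proposition.
\end{proof}

\begin{theorem}\label{T:trunc}
Only finitely many modules $L(\mbf)$ are annihilated by $I_q$, and their highest weights are rational. Every prime ideal containing $I_q$ is the annihilator of one of them. In particular, there are finitely many such prime ideals.
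\end{theorem}

\begin{proof}
We may assume that $I_q$ is proper. The first assertion is then Lemma \ref{L:length} for $I=I_q$.

Now let $I\supset I_q$ be prime. By Lemma \ref{L:length} and Proposition \ref{P:half}, $M^+$ has a composition factor $L(\mbf)$ with $\GK L(\mbf)=d/2$. Put $I'=\Ann L(\mbf)\supset I$. Applying \eqref{upper} to $Y/I'$, we find that $\GK Y/I'\geq2\GK L(\mbf)=d$. A proper quotient of the prime algebra $A$ has dimension less than $d$, so $I'=I$.
\end{proof}

\section{Duflo's theorem and the prime spectrum}\label{Sec:Duflo}

It remains to combine the results of Sections \ref{Sec:rat} and \ref{Sec:trunc}.

\subsection{Primitive ideals}

\begin{theorem}\label{T:Duflo}
Every primitive ideal of $Y(\mfg)$ is the annihilator of a simple highest weight module. More precisely, $\Ann L(\mbf)=0$ whenever $\mbf$ is not rational, and the following conditions on a nonzero prime ideal $P$ are equivalent:
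\begin{enumerate}
\item $P$ is primitive;
\item $P$ is rational;
\item $P$ contains $I_q$ for some monic polynomial $q$;
\item $P=\Ann L(\mbf)$ for some rational highest weight $\mbf$.
\end{enumerate}
When they hold, $Y(\mfg)/P$ is Noetherian, and its Gelfand--Kirillov dimension is $2\hgt\mu$ for some dominant element $\mu$ of the coroot lattice.
\end{theorem}

\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ are Lemma \ref{L:closed}, Theorem \ref{T:rat} and Theorem \ref{T:trunc}, respectively, and $(4)\Rightarrow(1)$ is trivial. If $\Ann L(\mbf)\neq0$, then this ideal contains some $I_q$, so $\mbf$ is rational by Theorem \ref{T:trunc}. The last assertion follows from Lemma \ref{L:variety} and the discussion preceding it.
\end{proof}

\begin{corollary}\label{C:fibers}
The assignment $\mbf\mapsto\Ann L(\mbf)$ is a surjection, with finite fibers, from the set of rational highest weights onto the set of nonzero primitive ideals of $Y(\mfg)$. Every simple $Y(\mfg)$-module is either faithful or factors through a truncated Yangian in the sense of \cite{HZ}.
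\end{corollary}

\begin{proof}
The map is well defined by Theorem \ref{T:HZ} and surjective by Theorem \ref{T:Duflo}. Its fibers are finite by Theorem \ref{T:trunc}. A simple module which is not faithful has the same annihilator as some $L(\mbf)$ with $\mbf$ rational, so the last assertion follows from Theorem \ref{T:HZ}.
\end{proof}

\subsection{Prime ideals}

To treat a general prime ideal, we apply Theorems \ref{T:rat} and \ref{T:trunc} over its extended centroid.

\begin{theorem}\label{T:DM}
Every prime ideal of $Y(\mfg)$ is an intersection of annihilators of simple highest weight modules. In particular, $Y(\mfg)$ is a Jacobson ring. A nonzero prime ideal is primitive if and only if it is rational, and if and only if it is locally closed.
\end{theorem}

\begin{proof}
The zero ideal is covered by Theorem \ref{T:Duflo}, so let $P\neq0$ be prime. Let $C$ be the extended centroid of $A=Y/P$, and let $\Bbbk$ be an algebraic closure of $C$. By Lemma \ref{L:closed}, $AC\ot_C\Bbbk$ is closed over $\Bbbk$. It is the quotient of $Y\ot_\C\Bbbk$ by an ideal $P'$ with $P'\cap Y=P$.

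An element $c\in C$ is determined by any pair $(a,ca)\in A^2$ with $a\neq0$. Hence $\Bbbk$ has the cardinality of the continuum, and so it is isomorphic to $\C$ as an abstract field. Since the current presentation is defined over $\mathbb Q$, such an isomorphism extends to a ring isomorphism $Y\ot_\C\Bbbk\cong Y$ preserving the current generators. Theorems \ref{T:rat} and \ref{T:trunc} therefore show that $P'$ is the annihilator of a simple highest weight module over $\Bbbk$, with a rational highest weight $\mbf:Y^0\ot_\C\Bbbk\to\Bbbk$. By \eqref{Ann},
\[
P=\{y\in Y:\eta(YyY)\subset\mathfrak p\},\qquad\text{where }\ \mathfrak p=Y^0\cap\Ker\mbf.
\]
As $\mbf$ is rational, $\mbf(Y^0)$ lies in a finitely generated $\C$-subalgebra of $\Bbbk$. By the Nullstellensatz, $\mathfrak p$ is the intersection of the kernels of a family of characters $\mbf_s:Y^0\to\C$. Using \eqref{Ann} again, we obtain $P=\bigcap_s\Ann L(\mbf_s)$.

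If $P$ is locally closed, it must be one of the ideals in this intersection, so it is primitive. Conversely, if $P$ is primitive, then only finitely many prime ideals strictly contain it, by Theorems \ref{T:rat} and \ref{T:trunc}. Their product is not contained in $P$, so $P$ is locally closed. The equivalence with rationality is part of Theorem \ref{T:Duflo}.
\end{proof}

\begin{remark}\label{R:zero}
The zero ideal must be excluded from the last assertion: it is primitive and rational, but not locally closed. Indeed, no nonzero element of $Y^0$ is killed by all rational highest weights. By \eqref{Ann}, the intersection of the nonzero ideals $\Ann L(\mbf)$, with $\mbf$ rational, is therefore contained in the annihilator of every simple highest weight module, and so it is zero.
\end{remark}

\end{document}
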